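\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\lda}{\lambda}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{\textbf{On the supercritical Lane--Emden equation: blow up analysis and symmetry of solutions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

A basic question about the Lane--Emden equation
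\be\label{LE}
-\Delta u=u^p\quad\mbox{in }\R^n,\qquad n\ge 3,\quad p>1,
\ee
is whether its positive solutions are radially symmetric. Up to the Sobolev exponent the answer is known. Gidas and Spruck \cite{GS} showed that there is no positive solution for $p<\frac{n+2}{n-2}$. Caffarelli, Gidas and Spruck \cite{CGS} showed that for $p=\frac{n+2}{n-2}$ every positive solution is radial about some point. For each larger $p$ there is a positive radial solution, unique up to scaling. If $n\ge4$ and $p\ge\frac{n+1}{n-3}$, a radial solution in $\R^{n-1}$ gives a solution in $\R^n$ which is not radial. The question therefore concerns the range
\be\label{range}
\frac{n+2}{n-2}<p<\frac{n+1}{n-3}\qquad(p>5\mbox{ if }n=3).
\ee

In this range Bidaut-V\'eron and V\'eron \cite{BV} proved that positive homogeneous solutions are radial. They also described the behavior, at an isolated singularity and at infinity, of solutions satisfying
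\be\label{decay}
u(x)\le C|x|^{-2/(p-1)}.
\ee
Zou \cite{Zou} proved that entire solutions satisfying \eqref{decay} are radial; see also Guo \cite{Guo}. Nonradial homogeneous solutions for exponents above the range \eqref{range} were found by Dancer, Guo and Wei \cite{DGW}. To our knowledge it has not been known, in any dimension, whether \eqref{decay} can be dropped from Zou's theorem. We show that it can if $n=3$, and that it cannot if $n\ge4$.

The same question arises for $(-\Delta)^\sigma u=u^p$. We treat all real orders at once, in the integral form
\be\label{main}
u=G*u^p\quad\mbox{in }\R^n,\qquad G(x)=c_{n,\sigma}|x|^{2\sigma-n},
\ee
where $G$ is the fundamental solution of $(-\Delta)^\sigma$. Throughout, $n\ge2$ and $0<\sigma<n/2$, and a \emph{solution} is a positive continuous function satisfying \eqref{main}. A positive classical solution of \eqref{LE} is a solution with $\sigma=1$. Indeed, by the maximum principle $u-G*u^p$ is a nonnegative harmonic function, hence a constant, and the constant is zero because $G*u^p$ is finite. We write
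\[
m=\frac{2\sigma}{p-1},\qquad p_N=\frac{N+2\sigma}{N-2\sigma}\quad(p_N=\infty\mbox{ if }N\le2\sigma).
\]
For $1<p\le p_n$, a solution exists only if $p=p_n$, and it is then a standard bubble; see Chen, Li and Ou \cite{CLO}, Li \cite{Li}, and, for the extension problem, Jin, Li and Xiong \cite{JLX}. For singular solutions at the critical exponent we refer to \cite{CJSX} and the recent papers \cite{JLiaoX,Ko}.

\begin{thm}\label{thm:A}
Suppose that
\be\label{cond}
p>p_n\quad\mbox{and}\quad (n-1-2\sigma)p<n-1.
\ee
Then every solution of \eqref{main} is radially symmetric and nonincreasing about some point.
\end{thm}

Nothing is assumed at infinity, not even boundedness. The range \eqref{cond} is nonempty exactly when $n<2+2\sigma$, and it contains every $p>p_n$ exactly when $n\le1+2\sigma$. In particular we obtain the full classification for \eqref{LE} in three dimensions.

\begin{cor}
Let $p>5$, and let $\Phi$ be the radial solution of $-\Delta\Phi=\Phi^p$ in $\R^3$ with $\Phi(0)=1$. The positive $C^2$ solutions of $-\Delta u=u^p$ in $\R^3$ are exactly the functions $\lda^{2/(p-1)}\Phi(\lda(x-\xi))$ with $\lda>0$ and $\xi\in\R^3$.
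\end{cor}

Theorem \ref{thm:A} follows from an a priori energy estimate and a criterion which holds in every dimension.

\begin{thm}\label{thm:B}
Let $p>1$, and let $u$ be a solution of \eqref{main} with
\be\label{sublinear}
\liminf_{R\to\infty}\frac1R\int_{B_R}u^{p+1}=0.
\ee
Then $u$ is radially symmetric and nonincreasing about some point. If $p_n<p<p_{n-1}$, the converse also holds.
\end{thm}

In the range \eqref{range}, the bound \eqref{decay} implies \eqref{sublinear}, so this contains the theorem of Zou. The proof also applies to homogeneous solutions.

\begin{thm}\label{thm:C}
Let $p_n<p<p_{n-1}$. Suppose that $u$ is positive and continuous in $\R^n\setminus\{0\}$, is homogeneous of degree $-m$, and satisfies \eqref{main} there. Then $u=L|x|^{-m}$, where $L>0$ is determined by $L^{p-1}G*|x|^{-mp}=|x|^{-m}$.
\end{thm}

For $\sigma=1$ this is the result of \cite{BV}, which rests on the Bochner formula. The next theorem shows that the growth rate in \eqref{sublinear} and the dimension restrictions in Theorem \ref{thm:A} cannot be relaxed, apart from the borderline case $n=2+2\sigma$.

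\begin{thm}\label{thm:D}
There exists $\va=\va(n,\sigma)>0$ with the following property. Suppose that either

(i) $n>2+2\sigma$ and $p_n<p<p_n+\va$, or

(ii) $n>1+2\sigma$ and $p_{n-1}-\va<p<p_{n-1}$.

\noindent Then \eqref{main} has a bounded solution which is periodic in $x_n$, tends to zero as $|(x_1,\dots,x_{n-1})|\to\infty$, and satisfies $\int_{B_R}u^{p+1}\le CR$. In particular it is not radial.
\end{thm}

Thus symmetry holds for all solutions and all $p\in(p_n,p_{n-1})$ if and only if $n\le1+2\sigma$. For the Laplacian this means $n=3$. For $n\ge5$, the symmetry theorem of \cite{CGS} fails as soon as $p$ passes the Sobolev exponent.

\begin{rem}
When $n>1+2\sigma$ we do not determine the whole set of exponents for which symmetry fails. In particular, the case where $n=2+2\sigma$ and $p$ is close to $p_n$ is left open.
\end{rem}

For $\sigma\le1$ we also describe how local solutions blow up. When $\sigma=1$, a local solution is a nonnegative $C^2$ solution of $-\Delta u=u^p$, and $\B_r^+$ means $B_r$. When $\sigma<1$, it is a nonnegative solution of the Caffarelli--Silvestre extension problem, with trace $u$; see Section \ref{sec:ext}.

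\begin{thm}\label{thm:E}
Let $0<\sigma\le1$, and assume \eqref{cond}.

(i) There are $C,\delta>0$, depending only on $n,\sigma,p$, such that every local solution in $\B_8^+$ satisfies $\int_{B_1}u^{p+1}\le C$ and, for some point $\xi$,
\[
u(x)\le C|x-\xi|^{-m}\quad\mbox{in }B_\delta.
\]

(ii) For every local solution in $\B_8^+\setminus\{0\}$, $|x|^mu(x)$ tends to $0$ or to $L$ as $x\to0$.

(iii) For every solution of \eqref{main}, $|x|^mu(x)\to L$ as $|x|\to\infty$.
\end{thm}

By (i), blow up points are isolated and a fixed distance apart. For $n=3$ and $\sigma=1$, part (ii) removes the assumption \eqref{decay} from the description of isolated singularities in \cite{BV}.

Our argument has a parallel in the blow up analysis of Jin, Li and Xiong \cite{JLX} for $p\le p_n$, whose local estimates we use for Theorem \ref{thm:E}. There a Pohozaev identity, on a sphere which separates one blow up point from its neighbors, rules out clustering and leads to an energy bound. For $p>p_n$ the interior term of this identity changes sign. This has two consequences. Under \eqref{cond}, solutions can concentrate only on sets of dimension less than one. Separating spheres then still exist, and the identity bounds the energy inside them. In higher dimensions, the interior term can instead balance the attraction between neighboring bubbles, and this produces the chains in Theorem \ref{thm:D}(i).

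Several ideas are borrowed. Choosing good spheres and feeding the energy back into the estimate is due to Serrin and Zou \cite{SZ} and Souplet \cite{So}, in the subcritical case. The proof of Theorem \ref{thm:B} is an infinitesimal, localized form of the continuous Steiner symmetrization of Brock \cite{Br}. That method was applied to Riesz energies in \cite{CHVY} and to star bodies in \cite{MSY}. Section \ref{sec:local} uses the monotonicity formula of \cite{Pa,DDW} and, as in \cite{WW}, a limiting energy measure. Theorem \ref{thm:D} is in the spirit of the lattice solutions of Li, Wei and Xu \cite{LWX} and the bifurcation argument of Dancer \cite{Da}, which concern other equations.

Section \ref{sec:pre} collects local estimates, and Section \ref{sec:energy} proves the energy bound. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Section \ref{sec:sym}, Theorem \ref{thm:E} in Section \ref{sec:local}, and Theorem \ref{thm:D} in Section \ref{sec:non}. Two linear lemmas are placed in the Appendix.

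\section{Preliminaries}\label{sec:pre}

\subsection{The integral equation}

Put
\[
a=\frac{n-2\sigma}{2},\qquad \beta=2a-m,\qquad d=2(a-m)=\beta-m.
\]
If $u$ is a solution, so is $u_{\xi,r}(x)=r^mu(\xi+rx)$, and
\be\label{scale}
\int_{B_1}u_{\xi,r}^p=r^{-\beta}\int_{B_r(\xi)}u^p,\qquad
\int_{B_1}u_{\xi,r}^{p+1}=r^{-d}\int_{B_r(\xi)}u^{p+1}.
\ee
Condition \eqref{cond} says that $d>0$ and $\beta<1$. It implies $0<d<1$, which is the condition $p_n<p<p_{n-1}$.

We regularize the kernel by $G_\va(x)=c_{n,\sigma}(|x|^2+\va^2)^{-a}$. Then
\be\label{Geps}
0<G_\va\le G,\qquad |\nabla G_\va(x)|\le 2a\,G(x)\min(|x|^{-1},\va^{-1}).
\ee
If $f\ge0$ is $C^1$ near a compact set and $G*f$ is finite there, then $\nabla(G_\va*f)\to\nabla(G*f)$ uniformly on that set. To see this, split $f$ by a cutoff, and let the derivative fall on $f$ in the near part.

\begin{lem}\label{lem:int}
Let $p>1$, let $u$ be a solution, and put $f=u^p1_{B_3}$ and $h=u-G*f$. Then
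\[
\int f+\|h\|_{C^1(B_2)}\le C(n,\sigma,p).
\]
Moreover $u$ is smooth, and if $u\le M$ in $B_2$, then $|\nabla u|\le C(n,\sigma,p,M)$ in $B_1$.
\end{lem}

\begin{proof}
We have $u\ge c\int f$ in $B_3$. Hence $\int f\ge c(\int f)^p$, which bounds $\int f$ and then $\inf_{B_2}u$. For $x,\tilde x\in B_2$ and $|y|\ge3$ we have $|\nabla^kG(x-y)|\le C_kG(\tilde x-y)$. So $\|h\|_{C^k(B_2)}\le C_k\inf_{B_2}u$. The last two assertions follow by iterating the interior Schauder estimates for Riesz potentials; see \cite[Section 2.1]{JLX2}.
\end{proof}

\subsection{Local solutions and the extension problem}\label{sec:ext}

This subsection is used only for Theorem \ref{thm:E}. Let $0<\sigma<1$ and $X=(x,t)$. Let $\B_r^+(\xi)$ be the set where $|X-(\xi,0)|<r$ and $t\ge0$. A \emph{local solution} is a nonnegative function $U$, locally bounded up to $\{t=0\}$, with $t^{1-2\sigma}|\nabla U|^2$ locally integrable, which satisfies weakly
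\be\label{ext}
\mathrm{div}(t^{1-2\sigma}\nabla U)=0,\qquad -\lim_{t\to0}t^{1-2\sigma}\pa_tU=N_\sigma u^p,\qquad u=U(\cdot,0).
\ee
Here $N_\sigma=2^{1-2\sigma}\Gamma(1-\sigma)/\Gamma(\sigma)$. Put
\[
\G f(x,t)=c_{n,\sigma}\int_{\R^n}\frac{f(y)\,\ud y}{(|x-y|^2+t^2)^{a}}.
\]
By \cite{CS}, $\G f$ solves the linear problem with Neumann datum $N_\sigma f$. In particular $\G(u^p)$ is a local solution if $u$ solves \eqref{main}. For $\sigma=1$ we delete the variable $t$ and the weight, and we set $U=u$, $\G f=G*f$ and $N_1=1$. Half balls and half spheres then become balls and spheres in $\R^n$.

We use three estimates from \cite[Section 2]{JLX}, all classical for $\sigma=1$. The constants are local.
\begin{itemize}
\item For a nonnegative supersolution with zero Neumann datum, the weighted $L^1$ norm is bounded by a multiple of the infimum.
\item For a solution $H$ with zero Neumann datum, $|H|+|\nabla_xH|$ is bounded by a multiple of the weighted $L^1$ norm.
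\item For a bounded solution of \eqref{ext}, the functions $U$, $\nabla_xU$ and $t^{1-2\sigma}\pa_tU$ have H\"older norms controlled by $\sup U$.
\end{itemize}
The last one is stated in \cite{JLX} for $p\le p_n$, but its proof uses that restriction only to show that $U$ is bounded.

\begin{lem}\label{lem:loc}
Let $0<\sigma\le1$ and $p>1$, and let $U$ be a local solution in $\B_8^+$. Put $f=u^p1_{B_3}$ and $H=U-\G f$. Then:

(i) $\int f+\sup_{\B_2^+}(|H|+|\nabla_xH|)\le C\inf_{B_3}u\le C$.

(ii) $\int_{\B_1^+}t^{1-2\sigma}(U^2+|\nabla U|^2)\le C\int_{B_2}(u^2+u^{p+1})$.

(iii) If $u\le M$ in $B_2$, then $U$, $\nabla_xU$ and $t^{1-2\sigma}\pa_tU$ are bounded in $C^\alpha(\B_1^+)$ by $C(M)$, for some $\alpha=\alpha(M)>0$.
\end{lem}

\begin{proof}
Test \eqref{ext} with a radial cutoff function which equals $1$ on $\B_3^+$ and is supported in $\B_4^+$. With the first estimate above, this gives
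\[
\int f\le C\int_{\B_4^+}t^{1-2\sigma}U\le C\inf_{B_3}u.
\]
Since $\int f\ge|B_3|(\inf_{B_3}u)^p$, the infimum is bounded. The function $H$ has zero Neumann datum on $B_3$, and its weighted $L^1$ norm on $\B_3^+$ is at most $C\inf_{B_3}u$. This proves (i).

Since $\G f(x,t)\le\G f(x,0)$, part (i) gives $U(x,t)\le Cu(x)$ in $\B_2^+$. Now (ii) follows by testing with $U$ times the square of a cutoff function, and (iii) follows from the third estimate.
\end{proof}

\section{The Pohozaev identity and an energy bound}\label{sec:energy}

\begin{prop}\label{prop:energy}
Assume \eqref{cond}. Let $0\le u\in C^1(B_3)$ and $f=u^p1_{B_3}$. Suppose that $u=G*f+h$ in $B_2$, with $\int f+\|h\|_{C^1(B_2)}\le C_0$. Then
\[
\int_{B_1}u^{p+1}\le C(n,\sigma,p,C_0).
\]
\end{prop}

\begin{proof}
Let $F(r)=\int_{B_r}u^{p+1}$. Fix $1\le r_1<r_2\le2$, and put $\delta=r_2-r_1$.

\emph{Step 1: choice of spheres.} Apply the weak type $(1,1)$ maximal inequality on $\R$ to the image of $f\,\ud x$ under $x\mapsto|x|$. We obtain a set $E\subset(r_1,r_1+\delta/2)$ with $|E|\ge\delta/4$ such that
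\be\label{good}
\int_{||x|-\rho|\le r}f\le\frac{Cr}{\delta}\quad\mbox{for all }\rho\in E\mbox{ and }r>0.
\ee
Let $\eta(x)=|E\cap(|x|,\infty)|/|E|$. This function is radially nonincreasing and has Lipschitz constant at most $4/\delta$. It equals $1$ in $B_{r_1}$ and vanishes outside $B_{r_1+\delta/2}$.

\emph{Step 2: the Pohozaev identity.} Let $Y(x)=\eta(x)x$. Since $\mathrm{div}\,Y\le n\eta$,
\[
\int f\,Y\cdot\nabla u=-\frac1{p+1}\int u^{p+1}\,\mathrm{div}\,Y\ge-\frac n{p+1}\int\eta u^{p+1}.
\]
Symmetrizing in $x$ and $y$ with the kernel $G_\va$, and letting $\va\to0$, we also have
\[
\int f\,Y\cdot\nabla(G*f)=-a\iint\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^2}\,G(x-y)f(x)f(y).
\]
Insert $Y(x)-Y(y)=\eta(x)(x-y)+(\eta(x)-\eta(y))y$ and $G*f=u-h$. It follows that
\be\label{poh}
\Big(a-\frac n{p+1}\Big)\int\eta u^{p+1}\le C+CJ,\qquad
J=\iint\frac{|\eta(x)-\eta(y)|}{|x-y|^{2a+1}}f(x)f(y).
\ee
The coefficient on the left is positive because $p>p_n$.

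\emph{Step 3: estimate of $J$.} The pairs with $|x-y|>\delta/4$ contribute at most $C\delta^{-2a-1}$. Let $r=2^{-j}\delta/4$ with $j\ge0$, and consider a pair with $r/2<|x-y|\le r$ and $\eta(x)\ne\eta(y)$. Both points lie in $B_{r_2}$, and some $\rho\in E$ lies between $|x|$ and $|y|$. By \eqref{good}, $\int_{B_r(x)}f\le Cr/\delta$. Let $g=f1_{B_{r_2}}$, and let $\mathcal Mg$ be its maximal function. The contribution of these pairs is at most
\[
\frac C\delta\,r^{-2a}\int g\,\min\Big(\frac r\delta,\ r^n\mathcal Mg\Big)
\le\frac C{\delta^2}\,r^{1-2a+\theta(n-1)}\int g\,(\mathcal Mg)^\theta
\]
for any $\theta\in(0,1)$. By the second inequality in \eqref{cond}, we can fix $\theta$ with
\[
\max\Big(0,\frac{2a-1}{n-1}\Big)<\theta<\frac1p.
\]
The sum over $j$ then converges. The maximal theorem in $L^{1+\theta}$ and H\"older's inequality give
\[
\int g\,(\mathcal Mg)^\theta\le C\int g\,u^{p\theta}\le CF(r_2)^{p\theta}.
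\]

\emph{Step 4.} Since $p\theta<1$, \eqref{poh} and Young's inequality yield
\[
F(r_1)\le\tfrac12F(r_2)+C(r_2-r_1)^{-k}
\]
for some $k=k(n,\sigma,p)$. Iterate this along the radii $2-\tau^j$, where $\tau<1$ and $\tau^k>1/2$. As $F(2)<\infty$, we obtain $F(1)\le C$.
\end{proof}

By Lemmas \ref{lem:int} and \ref{lem:loc}, the proposition applies both to solutions of \eqref{main} and to local solutions in $\B_8^+$, with $C_0=C_0(n,\sigma,p)$.

\section{Proofs of Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}}\label{sec:sym}

We decompose $u^p$ into segments parallel to a fixed direction. The equation says that each segment is in equilibrium under the attraction of the others. This will force all the midpoints to lie on one hyperplane. Write
\[
e(R)=\frac1R\int_{B_R}u^{p+1}.
\]
For $u$ as in Theorem \ref{thm:C} we have $e(R)=CR^{d-1}$, so \eqref{sublinear} holds in that case too. Such a $u$ is smooth away from the origin, by the proof of Lemma \ref{lem:int}.

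\begin{prop}\label{prop:plane}
Let $u$ satisfy \eqref{sublinear}, and be either a solution of \eqref{main} or a function as in Theorem \ref{thm:C}. Then there is $\lda\in\R$ such that $u(x_1,x')$ is even in $x_1-\lda$ and nonincreasing in $|x_1-\lda|$.
\end{prop}

\begin{proof}
\emph{Step 1: chords.} For $x'\in\R^{n-1}\setminus\{0\}$ and $h>0$, we call each connected component $I$ of $\{s:u(s,x')>h\}$ a \emph{chord}. It carries the labels $(x',h)$, and we identify it with the segment $I\times\{x'\}$. Let $\ud I$ be the measure $ph^{p-1}\,\ud h\,\ud x'$ times the counting measure on components. Indexing each component by the first rational number it contains, in a fixed enumeration, makes this a $\sigma$-finite measure. For measurable $\psi\ge0$,
\be\label{cake}
\int\ud I\int_I\psi=\int_{\R^n}\psi\,u^p.
\ee

Almost every chord is bounded. Otherwise there would be $h_0,T>0$ and a bounded set of $x'$ of positive measure on which $u(s,x')>h_0$ for all $s>T$, or for all $s<-T$. This contradicts \eqref{sublinear}. For a bounded chord $I=(l,r)$, let $c_I$ be its midpoint and put $\phi_I=\tanh c_I$.

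Take $\chi\in C_c^\infty(B_R)$ with $0\le\chi\le1$, $\chi=1$ in $B_{R/2}$ and $|\nabla\chi|\le3/R$. Put $u_\va=G_\va*u^p$ and $u_0=u$, and define
\[
S_\va=\int\phi_I\,\ud I\int_I\chi\,\pa_1u_\va,\qquad\va\ge0.
\]

\emph{Step 2: each chord is in equilibrium.} Since $u=h$ at both ends of $I$,
\[
\int_I\chi\,\pa_1u=-\int_I(u-h)\,\pa_1\chi.
\]
By \eqref{cake}, $|S_0|\le3e(R)$, provided that the integral defining $S_0$ converges absolutely. We claim that it does, and that
\be\label{S}
\lim_{\va\to0}|S_\va|=|S_0|\le3e(R).
\ee

If $u$ is a solution, this is clear, because $\nabla u_\va\to\nabla u$ uniformly in $B_R$. In the homogeneous case, $\nabla u_\va\to\nabla u$ away from the origin. Also $|\nabla u_\va(x)|\le C|x|^{-m-1}$ uniformly in $\va$, by scaling and the splitting described after \eqref{Geps}. Since $mp+d=n-m>1$, we can fix $\alpha$ with $1-d<\alpha<\min(1,mp)$. A chord at level $h$ lies in a ball of radius $Ch^{-1/m}$ about the origin, so $|\phi_I|\le|c_I|^\alpha\le Ch^{-\alpha/m}$. The total weight $|\phi_I|$ of the chords through $x$ is therefore at most
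\[
C\int_0^{u(x)}h^{p-1-\alpha/m}\,\ud h\le C|x|^{\alpha-mp}.
\]
The function $|x|^{\alpha-mp-m-1}=|x|^{\alpha+d-1-n}$ is locally integrable. So \eqref{S} follows by dominated convergence.

\emph{Step 3: chords attract each other.} Let $\va>0$. By \eqref{cake},
\[
S_\va=\iint\ud I\,\ud J\int_I\int_J\phi_I\,\chi(x)\,\pa_1G_\va(x-y),
\]
where $x$ runs over $I$ and $y$ over $J$. By \eqref{Geps}, this integral converges absolutely. Exchange $(I,x)$ with $(J,y)$, use that $\pa_1G_\va$ is odd, and add the two expressions. We get $2S_\va=A+A'$, where
\begin{align*}
A&=\iint(\phi_I-\phi_J)\,\ud I\,\ud J\int_I\int_J\chi(x)\,\pa_1G_\va(x-y),\\
A'&=\iint\phi_J\,\ud I\,\ud J\int_I\int_J(\chi(x)-\chi(y))\,\pa_1G_\va(x-y).
\end{align*}
The integrand of $A'$ vanishes unless $x$ or $y$ lies in $B_R$. So \eqref{Geps}, \eqref{cake} and the equation give
\[
|A'|\le\frac CR\int_{B_R}u^p\,(G*u^p)=Ce(R).
\]

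To estimate $A$, fix $I=(l,r)$ with label $x'$ and $J$ with label $y'$, and put
\[
g(s)=g^\va_{I,J}(s)=\int_JG_\va(s-\tau,x'-y')\,\ud\tau.
\]
This function is even about $c_J$ and strictly decreasing in $|s-c_J|$. Suppose that $c_I>c_J$. Then $g(l)>g(r)$, and $g\ge g(r)$ on $I$. Integrating by parts with $g-g(r)$, we find
\[
\int_I\chi\,g'=-\chi(l,x')\big(g(l)-g(r)\big)-\int_I\pa_1\chi\,\big(g-g(r)\big).
\]
The last integral is at most $\int_I|\pa_1\chi|\,g$ in absolute value. The case $c_I<c_J$ is symmetric. Let $\chi_I$ be the smaller of the values of $\chi$ at the two ends of $I$. In all cases,
\[
(\phi_I-\phi_J)\int_I\chi\,g'\le-\chi_I\,|\phi_I-\phi_J|\,|g(l)-g(r)|+2\int_I|\pa_1\chi|\,g.
\]
Now $\int g^\va_{I,J}\,\ud J=u_\va\le u$ on $I$. So the last term integrates over all pairs to at most $6e(R)$. Altogether,
\be\label{tension}
\iint\chi_I\,|\phi_I-\phi_J|\,\big|g^\va_{I,J}(l)-g^\va_{I,J}(r)\big|\,\ud I\,\ud J\le-2S_\va+Ce(R),
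\ee
with $C$ independent of $\va$ and $R$.

\emph{Step 4.} In \eqref{tension}, first let $\va\to0$, and then let $R\to\infty$ along a sequence with $e(R)\to0$. By \eqref{S} and Fatou's lemma,
\[
|\phi_I-\phi_J|\,\big|g^0_{I,J}(l)-g^0_{I,J}(r)\big|=0\quad\mbox{for almost all pairs }(I,J).
\]
Almost every pair has $x'\ne y'$. For such a pair, both factors are positive unless $c_I=c_J$. Hence almost all chords have the same midpoint $\lda$. Thus, for almost all $(x',h)$, the set $\{s:u(s,x')>h\}$ is empty or is one interval centered at $\lda$. The proposition follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:B} and \ref{thm:C}]
Proposition \ref{prop:plane} applies in every direction. Translate so that the hyperplanes for the coordinate directions pass through the origin. Then $u(-x)=u(x)$. If $u$ is symmetric in the hyperplane $\{x\cdot\omega=\lda\}$, where $|\omega|=1$, it is then also symmetric in $\{x\cdot\omega=-\lda\}$. Hence it has the period $4\lda\omega$. By \eqref{sublinear}, $\lda=0$. So $u$ is radial and nonincreasing. In Theorem \ref{thm:C} the center must be the singular point, and therefore $u=L|x|^{-m}$.

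Conversely, let $u$ be a solution which is radial and nonincreasing about the origin, and let $0<d<1$. By Lemma \ref{lem:int} and \eqref{scale}, $|x|^nu(x)^p\le C|x|^\beta$. That is, $u\le C|x|^{-m}$. Hence $e(R)\le CR^{d-1}\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply Proposition \ref{prop:energy} to $u_{0,R}$. By \eqref{scale}, $\int_{B_R}u^{p+1}\le CR^d$ for all $R>0$. Since $d<1$, Theorem \ref{thm:B} applies.
\end{proof}

\section{Local analysis near blow up points}\label{sec:local}

In this section $0<\sigma\le1$ and \eqref{cond} holds. Let $U$ be a local solution and $\xi\in\R^n$. For $\theta$ in the upper unit half sphere $S_+$, put $W(\tau,\theta)=r^mU((\xi,0)+r\theta)$, where $r=e^\tau$. Let $w=\theta_{n+1}^{1-2\sigma}$, and define the Pohozaev functional
\[
\Po(\xi,r)=\frac12\int_{S_+}w\big(|\nabla_\theta W|^2-W_\tau^2+m\beta W^2\big)-\frac{N_\sigma}{p+1}\int_{S^{n-1}}W^{p+1}.
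\]
It is invariant under the scaling of the equation.

For $\sigma<1$, the equation becomes
\[
W_{\tau\tau}+dW_\tau+w^{-1}\mathrm{div}_\theta(w\nabla_\theta W)-m\beta W=0,
\]
with weighted conormal derivative $N_\sigma W^p$ on $S^{n-1}$. For $\sigma=1$, the term $W^p$ is added to the left side instead. Multiply by $wW_\tau$ and integrate, first over $\{\theta_{n+1}>\va\}$ if $\sigma<1$. Lemma \ref{lem:loc}(iii) allows us to let $\va\to0$, and we obtain
\be\label{mono}
\Po(\xi,r_2)-\Po(\xi,r_1)=d\int_{\log r_1}^{\log r_2}\int_{S_+}w\,W_\tau^2\ \ge0.
\ee
If $U$ is a local solution near $(\xi,0)$, the same lemma gives $\Po(\xi,0+)=0$. For $\xi=0$ we have $W_\tau=r^m\Lambda U$, where $\Lambda U=X\cdot\nabla U+mU$.

\begin{lem}\label{lem:P}
There are $C,\va_0>0$, depending only on $n,\sigma,p$, such that the following hold.

(i) If $U$ is a local solution for $r/4<|X-(\xi,0)|<4r$, then $|\Po(\xi,r)|\le C$.

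(ii) If $U$ is a local solution in $\B^+_{16r}(\xi)$, then $\Po(\xi,r)\le C(\kappa+\kappa^{2/(p+1)})$, where $\kappa=r^{-d}\int_{B_{4r}(\xi)}u^{p+1}$.

(iii) If $U$ is a local solution in $\B^+_{4\lda}(\xi)$, $u(\xi)=\lda^{-m}$, and $u\le2^m\lda^{-m}$ in $B_\lda(\xi)$, then $\Po(\xi,\lda)\ge\va_0$.
\end{lem}

\begin{proof}
We may take $\xi=0$ and $r=\lda=1$.

(i) Apply Proposition \ref{prop:energy} and Lemma \ref{lem:loc}(ii) on small half balls, and use the interior Harnack and gradient estimates away from $t=0$. This bounds $\int t^{1-2\sigma}(U^2+|\nabla U|^2)$ and $\int u^{p+1}$ on the region $1/2\le|X|\le2$. So $\int_{1/2}^2|\Po(0,r)|\,\ud r\le C$, and (i) follows from \eqref{mono}.

(ii) We have $\Po(0,1)\le\int_1^2\Po(0,r)\,\ud r$. Now use Lemma \ref{lem:loc}(ii) and H\"older's inequality.

(iii) By Lemma \ref{lem:loc}(iii), $\Lambda U$ has a uniform modulus of continuity near $0$, where it equals $m$. So $\Lambda U\ge m/2$ in a half ball of fixed radius, and \eqref{mono} gives the claim.
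\end{proof}

Points as in (iii) are selected in the usual way. Let $\xi$ maximize $(r-|x-x_0|)^mu(x)$ over $\overline{B_r(x_0)}$. Put $\lda=u(\xi)^{-1/m}$ and $K=(r-|\xi-x_0|)/(2\lda)$. Then
\be\label{select}
u\le2^m\lda^{-m}\ \mbox{ in }B_{K\lda}(\xi),\qquad (2K)^m\ge(r/2)^m\sup_{B_{r/2}(x_0)}u.
\ee

Let $U_*=\G(L^p|x|^{-mp})$, whose trace is $L|x|^{-m}$. Its Pohozaev functional about the origin is the constant
\[
\Theta=N_\sigma\Big(\frac12-\frac1{p+1}\Big)|S^{n-1}|L^{p+1}>0.
\]

\begin{prop}\label{prop:pinch}
Let $U_i$ be local solutions for $R_i^{-1}<|X|<R_i$, where $R_i\to\infty$. Suppose that $\Po_i(0,R)-\Po_i(0,1/R)\to0$ for every $R>1$. Then, along a subsequence and locally uniformly away from the origin, one of the following holds:
\[
U_i\to0\ \mbox{ and }\ \Po_i(0,1)\to0,\qquad\mbox{or}\qquad U_i\to U_*\ \mbox{ and }\ \Po_i(0,1)\to\Theta.
\]
\end{prop}

\begin{proof}
As in the proof of Lemma \ref{lem:P}(i), the energies of $U_i$ are locally bounded away from the origin. So we may assume that $u_i^{p+1}\,\ud x$ converges weakly to a Radon measure $\mu$ on $\R^n\setminus\{0\}$. By \eqref{mono}, $\Lambda U_i\to0$ locally in the weighted $L^2$ norm.

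The function $\Lambda U_i$ is a weak solution of the linearized problem. This follows by taking difference quotients along the family of rescaled solutions. Let $\varphi$ be smooth, even in $t$, and compactly supported away from the origin. Test the linearized problem with $U_i\varphi$, test \eqref{ext} with $\varphi\Lambda U_i$, and subtract. We obtain
\[
N_\sigma(p-1)\int_{\R^n}u_i^p\,\Lambda u_i\,\varphi
=-\int\Lambda U_i\Big(2t^{1-2\sigma}\nabla U_i\cdot\nabla\varphi+U_i\,\mathrm{div}(t^{1-2\sigma}\nabla\varphi)\Big).
\]
The right side tends to zero. The integral on the left equals
\[
-\frac1{p+1}\int_{\R^n}u_i^{p+1}\,(x\cdot\nabla_x\varphi+d\varphi).
\]
Hence $\mu$ is the product of $r^{d-1}\ud r$ and a finite measure on $S^{n-1}$. In particular, $\mu(\overline{B_r(x_0)})\le C(x_0)\,r$ for $x_0\ne0$ and small $r$.

Suppose that $u_i(x_i)\to\infty$ along a subsequence, with $x_i\to x_0\ne0$. Fix a small $r$, and apply \eqref{select} in $B_r(x_0)$ to obtain $\xi_i$ and $\lda_i\to0$. By \eqref{mono} and Lemma \ref{lem:P}(iii), $\Po_i(\xi_i,r)\ge\va_0$ for large $i$. On the other hand, the quantities $\kappa_i$ of Lemma \ref{lem:P}(ii) satisfy $\limsup\kappa_i\le Cr^{1-d}$. Since $d<1$, this is a contradiction for small $r$.

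So $u_i$ is locally bounded away from the origin. By Lemma \ref{lem:loc}(iii) and interior estimates, along a subsequence $U_i$, $\nabla_xU_i$ and $t^{1-2\sigma}\pa_tU_i$ converge locally uniformly. Hence $\Po_i(0,1)$ converges to the functional of the limit $U$, and $U$ is a local solution with $\Lambda U=0$. The difference $U-\G(u^p)$ is homogeneous of degree $-m$ and has zero Neumann datum. Its restriction $W$ to $S_+$ satisfies $\int w(|\nabla_\theta W|^2+m\beta W^2)=0$, so it vanishes. Thus $u=G*u^p$. By Theorem \ref{thm:C}, $U=0$ or $U=U_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:E}]
In (ii), $\Po(0,r)$ is monotone and bounded as $r\to0$. So Proposition \ref{prop:pinch} applies to $r_i^mU(r_iX)$ for every sequence $r_i\to0$. The value of $\lim_{r\to0}\Po(0,r)$ decides which alternative occurs, independently of the sequence. This proves (ii). The same argument with $r\to\infty$ proves (iii); there the limit of $\Po$ is positive by \eqref{mono}, because $\Po(0,0+)=0$ and $\Lambda U(0)>0$.

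The energy bound in (i) is Proposition \ref{prop:energy}. Suppose that the pointwise bound fails. Then there are local solutions $U_i$ in $\B_8^+$ such that
\be\label{fail}
\sup_{x\in B_{1/i}}|x-\xi|^mu_i(x)>i\quad\mbox{for every }\xi.
\ee
Take $\xi=0$ in \eqref{fail}, and apply \eqref{select} in $B_{2/i}$. We obtain $\xi_i$, $\lda_i$ and $K_i\to\infty$. Using \eqref{fail} again, choose $x_i\in B_{1/i}$ with $r_i^mu_i(x_i)>i$, where $r_i=|x_i-\xi_i|$. Then $r_i\to0$, and $r_i/\lda_i\to\infty$ by \eqref{select}.

By Lemma \ref{lem:P}, $\Po_i(\xi_i,\cdot)$ is nondecreasing on $[\lda_i,1]$ with values in $[\va_0,C]$. The intervals $(\lda_i,r_i)$ and $(r_i,1)$ have logarithmic lengths tending to infinity. Divide each into $k_i$ pieces of equal logarithmic length, where $k_i\to\infty$ so slowly that these lengths still tend to infinity. In each interval, choose a piece on which $\Po_i$ increases by at most $C/k_i$. Let $r_i'<r_i''$ be the logarithmic midpoints of the two chosen pieces.

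Proposition \ref{prop:pinch} applies to $U_i$ rescaled about $\xi_i$ by $r_i'$, and also by $r_i''$. Since $\Po_i\ge\va_0$, both $\Po_i(\xi_i,r_i')$ and $\Po_i(\xi_i,r_i'')$ tend to $\Theta$. By monotonicity, $\Po_i(\xi_i,Rr_i)\to\Theta$ for every $R>0$. So the proposition also applies at the scale $r_i$, and it gives $r_i^mu_i(x_i)\to L$. This is a contradiction.
\end{proof}

\section{Nonradial solutions and proof of Theorem \ref{thm:D}}\label{sec:non}

In both constructions the exponent $p$ is one of the unknowns. It compensates for the scaling invariance of the bubble. For $N>2\sigma$, let $G_N$ be the Riesz kernel in $\R^N$, and write $\jb x=(1+|x|^2)^{1/2}$. Let $W=c\jb x^{2\sigma-N}$ be the bubble, so that $W=G_N*W^{p_N}$, and put $V=p_NW^{p_N-1}$. We use the elementary bound
\be\label{riesz}
G_N*\jb{\cdot}^{-\gamma-2\sigma}\le C\jb x^{-\min(\gamma,N-2\sigma)},\qquad\gamma>0,\quad\gamma\ne N-2\sigma.
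\ee

\subsection{Exponents close to $p_n$}

Here $N=n$ and $a>1$. Fix $\gamma,\gamma'$ with
\[
a<\gamma<\gamma'<2a-1,\qquad \gamma'+2\sigma<\gamma p_n.
\]
This is possible because $\gamma p_n=\gamma+2\sigma\gamma/a$. Let $X_\gamma$ be the space of continuous functions on $\R^n$ which are even in each variable, with the norm $\sup\jb x^\gamma|u|$. The map $(u,p)\mapsto|u|^p$ is $C^1$ from $X_\gamma\times\R$ to $X_{\gamma'+2\sigma}$, for $p$ near $p_n$. By \eqref{riesz} and the Arzel\`a--Ascoli theorem, $T_\infty g=G*g$ is compact from $X_{\gamma'+2\sigma}$ to $X_\gamma$.

For $\ell\ge1$, let $\tilde g$ be the function which is $\ell$-periodic in $x_n$ and equals $g$ on $\{|x_n|\le\ell/2\}$. Fix an even cutoff function $\zeta$ which equals $1$ on $[-\frac12,\frac12]$ and is supported in $[-\frac34,\frac34]$. Put
\[
T_\ell g=\zeta(x_n/\ell)\,G*\tilde g.
\]
Then $T_\ell g-T_\infty g=\zeta\,G*(\tilde g-g)-(1-\zeta)\,G*g$. By Lemma \ref{lem:lattice} and \eqref{riesz},
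\be\label{Tl}
|T_\ell g-T_\infty g|(x)\le C\|g\|_{X_{\gamma'+2\sigma}}(\ell+|x|)^{-\gamma'}.
\ee
So $T_\ell\to T_\infty$ in operator norm, as maps into $X_\gamma$. For fixed $g$, the function $T_\ell g$ depends continuously on $\ell$, locally uniformly in $x$, by dominated convergence. By \eqref{Tl} the dependence is continuous in $X_\gamma$ as well.

Define
\[
\mathcal F_\ell(u,p)=\big(u-T_\ell|u|^p,\ u(0)-W(0)\big)\in X_\gamma\times\R.
\]
We have $\mathcal F_\infty(W,p_n)=0$. The derivative $D$ of $\mathcal F_\infty$ at this point is the identity plus a compact operator. It is injective by Lemma \ref{lem:lin}, and hence invertible. For large $\ell$, the maps $\mathrm{id}-D^{-1}\mathcal F_\ell$ are uniform contractions of a small ball about $(W,p_n)$. Their fixed points $(u_\ell,p(\ell))$ depend continuously on $\ell$, and tend to $(W,p_n)$ as $\ell\to\infty$.

Let $g=|u_\ell|^{p(\ell)}$ and $u=G*\tilde g$. Then $u$ is positive and periodic, and it equals $u_\ell$ on $\{|x_n|\le\ell/2\}$. So $u$ solves \eqref{main} with $p=p(\ell)$. It is not a bubble, and the Liouville theorem quoted in the Introduction therefore gives $p(\ell)>p_n$. By continuity, $p(\ell)$ takes all values in some interval $(p_n,p_n+\va)$. The remaining assertions follow from $u_\ell\in X_\gamma$, since $\gamma(p+1)>n$. This proves Theorem \ref{thm:D} in case (i).

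\subsection{Exponents close to $p_{n-1}$}

Here $N=n-1>2\sigma$ and $q=p_N$. We write $x=(y,z)\in\R^N\times\R$, and regard $W$ and $V$ as functions of $y$. For $\mu>0$, let $K_\mu$ be convolution in $\R^n$ with $\mu^{-1}G(y,z/\mu)$. It acts on $g(y)\cos kz$ as $(-\Delta_y+k^2\mu^2)^{-\sigma}$ acts on $g$. If $v=K_\mu v^p$, then $v(y,\mu z)$ solves \eqref{main}.

\emph{Step 1: the critical frequency.} The operator
\[
A_\mu=V^{1/2}(-\Delta_y+\mu^2)^{-\sigma}V^{1/2}
\]
is compact and self-adjoint on $L^2(\R^N)$, and it has a positive kernel. Its norm is continuous and strictly decreasing in $\mu$, and tends to zero as $\mu\to\infty$. Testing with $V^{1/2}W$ shows that $\liminf_{\mu\to0}\|A_\mu\|\ge q>1$. So $\|A_{\mu_0}\|=1$ for exactly one $\mu_0>0$. The eigenvalue $1$ of $A_{\mu_0}$ is simple, with a positive radial eigenfunction $V^{1/2}\psi$, and
\[
\psi=(-\Delta_y+\mu_0^2)^{-\sigma}(V\psi).
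\]
Repeated use of Young's inequality shows that $\psi$ is bounded and continuous. Repeated use of \eqref{riesz} then gives $\psi\le CW$.

\emph{Step 2: bifurcation.} Fix $N/q<\gamma<\gamma'<N-2\sigma$. Let $Y_\gamma$ be the space of continuous functions which are radial in $y$, and even and $2\pi$-periodic in $z$, with the norm $\sup\jb y^\gamma|v|$. The map $(v,p)\mapsto|v|^p$ is $C^1$ into $Y_{\gamma'+2\sigma}$, for $p$ near $q$. The operator $K_\mu:Y_{\gamma'+2\sigma}\to Y_\gamma$ is compact. It is smooth in $\mu$, because the $\mu$-derivatives of its kernel are dominated by the kernel. Define
\[
\mathcal F(\mu;v,p)=\Big(v-K_\mu|v|^p,\ \int_0^{2\pi}\big(v(0,z)-W(0)\big)\,\ud z\Big).
\]
Then $\mathcal F(\mu;W,q)=0$ for all $\mu$. The derivative $D_\mu$ in $(v,p)$ at this point is the identity plus a compact operator.

Let $(\varphi,s)\in\ker D_{\mu_0}$, and expand $\varphi$ in a cosine series in $z$. By Lemma \ref{lem:lin}, $s=0$ and the zeroth coefficient vanishes. The coefficients with $k\ge2$ vanish because $\|A_{k\mu_0}\|<1$. So the kernel is spanned by $(\psi\cos z,0)$. The range is annihilated by pairing the first component with $V\psi\cos z$. This pairing, applied to $\pa_\mu D_\mu(\psi\cos z,0)$ at $\mu_0$, gives
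\[
2\pi\sigma\mu_0\int_{\R^N}V\psi\,(-\Delta_y+\mu_0^2)^{-\sigma-1}(V\psi)>0.
\]

We now apply the theorem of Crandall and Rabinowitz \cite[Theorem 1.7]{CR}. It requires continuity of $\mathcal F$, of its first derivatives and of $\pa_\mu D_{(v,p)}\mathcal F$, a kernel and a cokernel of dimension one, and the transversality just checked. It yields a continuous curve $(\mu(s),v_s,p(s))$ of zeros of $\mathcal F$ through $(\mu_0,W,q)$, with
\[
v_s=W+s\psi\cos z+o(s).
\]
Each $v_s=K_{\mu(s)}|v_s|^{p(s)}$ is positive, and it depends on $z$ for small $s\ne0$.

\emph{Step 3: $p(s)<q$ for small $s\ne0$.} We omit $s$, and take all integrals over one period. Put $f=v^p$, $f_\tau(y,z)=f(\tau y,z)$ and $E=\int v^{p+1}$. Since $\gamma p>N$, $f$ is integrable. Since $\gamma>m$, Lemma \ref{lem:int} applied at the scale $\jb y$ gives $\jb y|\nabla v|\le C$. Hence
\[
I(\tau)=\int vf_\tau=\tau^{-N}\int v(y/\tau,z)f
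\]
is differentiable in $\tau$. By Plancherel's theorem,
\[
Q(\tau):=\int f_\tau K_\mu f_\tau=c\,\tau^{-N}\sum_{k\in\mathbb Z}\int_{\R^N}(\tau^2|\xi|^2+k^2\mu^2)^{-\sigma}|\hat f_k(\xi)|^2\,\ud\xi .
\]
We have $Q(1)=E$. Since $f$ depends on $z$, we also have $Q'(1)>-(N+2\sigma)E$. The H\"older and Cauchy--Schwarz inequalities give
\[
I(\tau)\le E\,\tau^{-Np/(p+1)},\qquad I(\tau)\le\sqrt{E\,Q(\tau)},
\]
with equality in both at $\tau=1$. Comparing derivatives there,
\[
\frac{Np}{p+1}E=-I'(1)=-\frac12Q'(1)<\frac{N+2\sigma}2E.
\]
This says that $p<q$. By continuity, $p(s)$ takes all values in some interval $(q-\va,q)$. The remaining assertions follow from $v_s\in Y_\gamma$. The proof of Theorem \ref{thm:D} is complete.

\appendix
\section{Appendix}

\subsection{The linearized equation at a bubble}

\begin{lem}\label{lem:lin}
Let $N\ge1$, $N>2\sigma$ and $q=p_N$. Let $\varphi$ be bounded, continuous and even in each variable, with $\varphi(0)=0$. Suppose that, for some $s\in\R$,
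\[
\varphi=G_N*(V\varphi+sW^q\log W).
\]
Then $s=0$ and $\varphi=0$.
\end{lem}

\begin{proof}
Let $b=(N-2\sigma)/2$ and $Z=bW+x\cdot\nabla W$. Scaling invariance gives $Z=G_N*(VZ)$. Multiplying the equation by $VZ$ and integrating, we find that $s\int W^qZ\log W=0$. An integration by parts gives
\[
\int W^qZ\log W=\frac{b}{q+1}\int W^{q+1}>0.
\]
So $s=0$.

The rest is the known nondegeneracy of the bubble, as in \cite{DPS}. Iterating \eqref{riesz} gives $|\varphi|\le CW$. Under stereographic projection, $\varphi/W$ is then a bounded fixed point of an integral operator on $S^N$. By the Funk--Hecke formula, this operator acts on spherical harmonics of degree $k$ as multiplication by
\[
q\,\frac{\Gamma(k+b)\,\Gamma(b+2\sigma)}{\Gamma(k+b+2\sigma)\,\Gamma(b)}.
\]
These numbers decrease strictly in $k$, and equal $1$ for $k=1$. So $\varphi$ is a combination of $Z$ and the $\pa_jW$. Since $\varphi$ is even and $\varphi(0)=0\ne Z(0)$, it vanishes.
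\end{proof}

\subsection{An estimate for periodic potentials}

\begin{lem}\label{lem:lattice}
Let $0<\gamma'<n-1-2\sigma$ and $\ell>0$, and let $\rho(y)=\mathrm{dist}(y,\ell\mathbb Ze_n)$. If $|x_n|\le3\ell/4$, then
\[
\int_{|y_n|>\ell/2}G(x-y)\,\rho(y)^{-\gamma'-2\sigma}\,\ud y\le C(\ell+|x|)^{-\gamma'}.
\]
\end{lem}

\begin{proof}
By scaling we may take $\ell=1$. Write $y=(\bar y,y_n)$, so that $\rho(y)\ge|\bar y|$. Integrating first in $y_n$, we see that the Riesz potential of $|\bar y|^{-\gamma'-2\sigma}$ equals $C|\bar x|^{-\gamma'}$. This settles the case $|\bar x|\ge1$.

Let $|\bar x|\le1$. Where $|y-x|\le1/8$ and $|y_n|>1/2$, we have $\rho(y)\ge1/8$, so this part of the integral is bounded. Where $|y-x|>1/8$, we have $G(x-y)\le CG(2e_1-y)$, so this part is bounded by the first case.
\end{proof}

\end{document}
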